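\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newtheorem{notation}{Notation}

\newcommand{\p}{{\mathbb P}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\g}{{\mathbb G}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\con}{{\mathcal C}}
\newcommand{\da}{\dashrightarrow}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\length}{\operatorname{length}}

\begin{document}

\title{Smooth varieties parametrized by quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smooth complex projective varieties $Z$ that are images of a projective space under a rational map $\Phi$ defined by quadrics. Nothing is assumed on the base scheme of $\Phi$, nor on its degree. Up to isomorphic projection, they are the projective spaces, the quadratic Veronese varieties and some of their inner projections, the Segre products of two projective spaces, the quadrics, the Grassmannians of lines, the $10$-dimensional spinor variety, the $E_6$-variety, and five sporadic linear sections. The proof restricts $\Phi$ to the vertex of a quadric corresponding to a degenerate tangent hyperplane of $Z$. As a consequence, we determine the images of all special birational transformations of type $(2,b)$, we answer a question of Alzati and Sierra, and we show that their classification of the quadro-quadric ones holds with no hypothesis on the image.
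\end{abstract}
\maketitle

\section{Introduction}

We study rational maps $\Phi:\p^r\da Z\subset\p^{\alpha}$ defined by quadrics whose image $Z$ is smooth. In other words, we ask which linear projections of a quadratic Veronese variety, from an arbitrary centre, are smooth. These varieties appear throughout the theory of secant defective manifolds. The Severi and Scorza varieties are parametrized by quadrics \cite{zak}, and so are the general tangential projection of a secant defective manifold and the image of a special birational transformation of type $(2,b)$.

Any such $Z$ is conic-connected. By a theorem of Ionescu and Russo \cite{i-r1}, the problem therefore reduces to the case in which $Z$ is a prime Fano manifold. Conic-connected prime Fano manifolds are not classified, and they include the complete intersections of high index. As far as we know, the problem has been studied for prime Fano manifolds only when $\Phi$ is \emph{special}, that is, birational with smooth and irreducible base scheme, and then only under a further restriction on $Z$ or on the degree $b$ of the inverse. Fu and Hwang settled the case $b=1$ in \cite{f-h}. For $b=2$, the case $Z=\p^r$ is due to Ein and Shepherd-Barron \cite{e-sb}. Alzati and Sierra \cite{a-s} treated the case in which $Z$ is an LQEL-manifold (see also \cite{stagliano} for quadrics), and Li \cite{li} the case of complete intersections. For arbitrary $b$, Alzati and Sierra classified the special transformations onto linear sections of rational homogeneous varieties other than projective spaces and quadrics. They asked whether the image of a special transformation of type $(2,b)$ can be anything other than a projective space or an LQEL-manifold \cite[Question 1]{a-s}.

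In this paper we determine all the possible $Z$, with no assumption on $\Phi$. The base scheme may be singular, reducible or non-reduced, and $\Phi$ need not be birational. The list is given in Theorem \ref{thm:main}. The core of the paper is Theorem \ref{thm:prime}, which is a rigidity statement: \emph{if $Z$ is a prime Fano manifold other than a projective space, a quadric or a Grassmannian of lines, then every generically finite quadratic map onto $Z$ is a special birational transformation of type $(2,1)$}. We deduce in Corollary \ref{cor:special} that the question of Alzati and Sierra has a negative answer, and that their classification results hold without the LQEL and homogeneity hypotheses. An application to tangential projections is given in Corollary \ref{cor:tangential}. We do not classify the maps onto $\p^r$ or onto a quadric (see Remark \ref{rem:open}).

The strategy is the following. A hyperplane tangent to $Z$ at a general point $\Phi(p)$ corresponds to a quadric which is singular at $p$. If the tangency is degenerate then the vertex $\Lambda$ of this quadric has positive dimension, so the hyperplane is tangent to $Z$ along $Z_0=\Phi(\Lambda)$. The discriminant of quadrics has degree only $r+1$, and a Pl\"ucker type inequality then shows that $Z_0$ is a linear space or a quadric. As in Ein's work on dual defective manifolds \cite{ein}, the Hessian makes the normal bundle of $Z_0$ self-dual. In our setting this bundle is moreover trivialized by $\Phi$, up to a twist, away from the base locus. Comparing the two facts on a surface determines the map $\Lambda\da Z_0$, with two exceptions that lead to the Grassmannians. In the remaining cases we move the hyperplane and obtain so many base points that the inverse of $\Phi$ must be linear.

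\section{Preliminaries and first results}

We work over $\cc$. Let $V$ be a vector space of dimension $r+1$ and let $A\subset S^2V^*$ be a subspace of dimension $\alpha+1$. Let $\Phi:\p^r=\p(V)\da\p(A^*)=\p^{\alpha}$ be the associated map, let $X\subset\p^r$ be its base scheme, and let $Z$ be the closure of its image. We say that $Z$ is \emph{parametrized by quadrics}. Throughout the paper $Z$ is smooth of positive dimension. After restricting $\Phi$ to a general linear subspace, we assume that $\Phi$ is generically finite, so $\dim(Z)=r$.

Each $q\in A$ defines both a quadric in $\p^r$ and a hyperplane section $Z_q\subset Z$. We write $q(u,v)$ for the polar form of $q$, and $u\cdot v\in A^*$ for the functional $q\mapsto q(u,v)$. Thus $\Phi(u)=u\cdot u$. We use the same letter for a point and for a vector representing it, and $\widehat M$ denotes the affine cone over $M$.

If $A$ has a fixed component then $Z$ is a linear space. Otherwise $X$ has codimension at least $2$, so every section of $\O_Z(1)$ pulls back to a quadric. Hence the linearly normal model of $Z$ is also parametrized by quadrics, and \emph{we assume from now on that $A=H^0(\O_Z(1))$}.

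We say that $Z$ is a \emph{prime Fano manifold of index $i$} if $\pic(Z)$ is generated by $L:=\O_Z(1)$ and $-K_Z=iL$ with $i>0$. In this case we set
$$\nu:=2i-r.$$
The secant defect of $Z$ is $\delta(Z):=2r+1-\dim(SZ)$. Following \cite{russo}, $Z$ is an \emph{LQEL-manifold} if two general points lie on a $\delta(Z)$-dimensional quadric contained in $Z$, and a \emph{QEL-manifold} if this quadric is the whole entry locus. We denote by $S_4\subset\p^{15}$ the $10$-dimensional spinor variety. We will use two classification theorems.

\begin{theorem}[{\cite[Theorem 2.2]{i-r1}}]\label{thm:i-r}
A linearly normal conic-connected manifold of dimension $r$ is either a prime Fano manifold or one of the following:
\begin{enumerate}
\item[(i)] the Veronese variety $v_2(\p^r)$, or its projection from $\langle v_2(\p^l)\rangle$ for a linear subspace $\p^l\subset\p^r$ with $0\leq l\leq r-2$;
\item[(ii)] a Segre variety $\p^{a}\times\p^{a'}$;
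\item[(iii)] a hyperplane section of a Segre variety $\p^a\times\p^{a'}$ with $2\leq a\leq a'$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1 and \S 2]{f-h}}]\label{thm:f-h}
The linearly normal prime Fano manifolds that are images of special birational transformations of type $(2,1)$ are exactly the following:
\begin{enumerate}
\item[(i)] the quadric hypersurfaces of dimension at least $3$, the Grassmannians of lines $\g(1,n)$ with $n\geq 4$, the spinor variety $S_4$ and the $E_6$-variety;
\item[(ii)] the smooth linear sections of $\g(1,4)$ of codimension $1$ and $2$;
\item[(iii)] the linear sections of $S_4$ of codimension $1$, $2$ and $3$ that are general among those containing a fixed $\p^4\subset S_4$.
\end{enumerate}
\end{theorem}

Up to projective equivalence there are five varieties in (ii) and (iii).

\subsection{Some reductions}

\begin{proposition}\label{prop:nonprime}
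If $Z$ is not a prime Fano manifold then it is as in Theorem \ref{thm:i-r}, (i) or (ii).
\end{proposition}

\begin{proof}
Since $Z$ is not linear, a general line of $\p^r$ is mapped to a conic and $Z$ is conic-connected. We have to exclude case (iii), where $Z\subset\p^a\times\p^{a'}$ has equation $\sum_{j=0}^ax_jy_j=0$. The two projections composed with $\Phi$ are non-constant and their degrees add up to $2$. So $\Phi$ is induced by a linear map $V\to\cc^{a+1}\oplus\cc^{a'+1}$, which is injective because $\Phi$ is generically finite. Its image is totally isotropic for $\sum x_jy_j$. Hence $a+a'=\dim(V)\leq a'+1$, a contradiction.
\end{proof}

Fix a dense open subset $U\subset Z$ over which $\Phi:\p^r-X\to Z$ is finite and \'etale. Let $z\in U$ and $\Phi(p)=z$. Then $Z_q$ is singular at $z$ if and only if $q(p,-)=0$. In this case the Hessian of $Z_q$ at $z$ is identified, up to a non-zero scalar, with the form $\bar q$ induced by $q$ on $V/\langle p\rangle$. Let $f$ be the restriction to $A$ of the determinant of quadratic forms, a polynomial of degree $r+1$. The adjugate of $q$ is $\det(\bar q)\,p\otimes p$ in suitable bases, so
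\begin{equation}\label{eq:df}
df_q(q')=\det(\bar q)\,q'(p,p)\qquad\text{for all } q'\in A.
\end{equation}

\begin{lemma}\label{lem:first}
Let $Z$ be a prime Fano manifold different from $\p^r$. Then:
\begin{enumerate}
\item[(i)] $\nu\geq 2$;
\item[(ii)] if $Z$ is a hypersurface then it is a quadric.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Jacobian of $\Phi$ on $\p^r-X$ is a non-zero section of $\O(2i-r-1)$. So $\nu\geq 1$, and if $\nu=1$ then $\Phi$ is \'etale on $\p^r-X$. We now argue as in \cite{wang}. A line joining two points of $\p^r-X$ with the same image is either contracted, or is disjoint from $X$ and a double cover of a line. In both cases $\Phi$ ramifies somewhere on $\p^r-X$. Therefore $\Phi$ is an open immersion on $\p^r-X$, and $\pic(Z)\to\pic(\p^r-X)$ is onto. This is absurd, as $L$ is sent to $\O(2)$.

(ii) Let $d=\deg(Z)$. The dual variety $Z^*\subset\p(A)$ is a hypersurface of degree $d(d-1)^r$ on which $f$ vanishes. A general tangent hyperplane has non-degenerate Hessian, so $f\neq 0$ by \eqref{eq:df}. Hence $d(d-1)^r\leq r+1$, and $d=2$.
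\end{proof}

\subsection{Maps with a large base locus}

The lines in a prime Fano manifold $Z$ passing through a general point $z$ are free. If there are any, they are parametrized by a smooth scheme $\mathcal L_z\subset\p^{r-1}$ of pure dimension $i-2$. As observed in \cite{a-s}, the line $\langle p,x\rangle$ is mapped to a line for $x\in X$ and general $p$, so $\dim(X)\leq i-2$ when $X\neq\emptyset$. The extremal case is easy to describe.

\begin{proposition}\label{prop:criterion}
Let $Z$ be a prime Fano manifold different from $\p^r$. If $\Phi$ is birational, $X\neq\emptyset$ and $\dim(X)\geq i-2$ then $\Phi$ is a special birational transformation of type $(2,1)$.
\end{proposition}

\begin{proof}
Let $X_1\subset X$ be an irreducible component of dimension $i-2$. The lines $\Phi(\langle p,x\rangle)$ with $x\in X_1$ form a covering family with an $(i-2)$-dimensional subfamily through a general point. So they are dense in a component of the variety of lines of $Z$. By \cite[II.3.7]{kollar} we get:
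\begin{itemize}
\item[($*$)] a general one of these lines avoids any given closed subset of $Z$ of codimension at least $2$.
\end{itemize}
Let $\Phi^{-1}$ be given by sections of $\O_Z(b)$ without fixed component. A general line as above avoids their base locus and is mapped isomorphically to a line. Hence $b=1$.

Thus $A$ contains $r+1$ quadrics defining the identity of $\p^r$, that is, $x_0V^*\subset A$ for some linear form $x_0$. Choosing coordinates, we can write $A=x_0V^*\oplus A'$, where $A'$ is spanned by quadrics $g_j$ in $x_1,\dots,x_r$. Then $X$ is the scheme $\{x_0=0,\ g_j=0\}$, and $Z-Z_{x_0^2}$ is the graph of the map $(g_j)$ on $\cc^r$. The scheme of lines through any point of this graph is defined in $\p^{r-1}$ by the equations $g_j=0$. Therefore $X\cong\mathcal L_z$ is smooth of pure dimension $i-2$.

It remains to see that $X$ is irreducible. Let $W$ be the blowing-up of $\p^r$ along $X$, and let $W\to Z$ be the induced birational morphism. By ($*$), no exceptional divisor of $W\to\p^r$ is contracted by $W\to Z$. So the components of $X$ give distinct components of $Z_{x_0^2}$. This divisor is irreducible, because it generates $\pic(Z)$.
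\end{proof}

\section{The classification}

The main results of the paper are the following:

\begin{theorem}\label{thm:main}
A smooth non-degenerate projective variety is parametrized by quadrics if and only if it is one of the following, or an isomorphic projection of one of them:
\begin{enumerate}
\item[(i)] a projective space;
\item[(ii)] $v_2(\p^r)$, or its projection from $\langle v_2(\p^l)\rangle$ with $0\leq l\leq r-2$;
\item[(iii)] a Segre variety $\p^a\times\p^{a'}$;
\item[(iv)] a quadric hypersurface, a Grassmannian of lines, the spinor variety $S_4$ or the $E_6$-variety;
\item[(v)] one of the five linear sections in Theorem \ref{thm:f-h}, (ii) and (iii).
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:prime}
Let $\Phi:\p^r\da Z$ be a generically finite map defined by quadrics onto a linearly normal prime Fano manifold. If $Z$ is not a projective space, a quadric hypersurface or a Grassmannian of lines then $\Phi$ is a special birational transformation of type $(2,1)$.
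\end{theorem}

In view of Lemma \ref{lem:first}(ii), \emph{we assume until the end of the proof of Theorem \ref{thm:prime} that $Z\subset\p^{\alpha}$ is a prime Fano manifold of codimension $\alpha-r\geq 2$}.

\subsection{The contact loci of $Z$}

Consider the conormal variety
$$\con:=\{(z,q)\mid Z_q\text{ is singular at }z\}\subset Z\times\p(A),$$
with projections $\pi:\con\to Z$ and $\gamma:\con\to\p(A)$. It is a $\p^{\alpha-r-1}$-bundle over $Z$, of dimension $\alpha-1$. Its Picard group is freely generated by $L$ and $\xi:=\gamma^*\O(1)$, and
\begin{equation}\label{eq:K}
K_{\con}=-(\alpha-r)\xi-(\nu-1)L.
\end{equation}
The Hessians give a map $\hess:\pi^*T_Z(-L-\xi)\to\pi^*\Omega_Z$ whose cokernel is $\Omega_{\con/\p(A)}$. Its determinant is a section of $r\xi-\nu L$.

\begin{notation}\label{not:I}
If $\det(\hess)$ vanishes identically, we set $\varepsilon:=0$ and $I:=\con$. Otherwise we set $\varepsilon:=1$, and we let $I$ be an irreducible component of $\{\det(\hess)=0\}$ dominating $Z$. It exists because the fibres of $\pi$ have positive dimension. Let $\Gamma:=\gamma(I)$.

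Fix a general $(z,q)\in I$. Let $\Lambda=\p^k\subset\p^r$ be the vertex of the quadric $q$. Then $k$ is the corank of $\hess$ at $(z,q)$, so $k\geq 1$. Let $\Phi_0:\Lambda\da Z_0$ be the restriction of $\Phi$, where $Z_0$ is the closure of the image. We set $m:=r-k>0$ and
$$A_0:=\{q'\in A\mid q'_{|\Lambda}=0\}.$$
Finally, $T\subset A$ denotes the tangent space to $\widehat\Gamma$ at $q$.
\end{notation}

\begin{lemma}\label{lem:contact}
With this notation:
\begin{enumerate}
\item[(i)] $\dim(Z_0)=k$, the fibre of $I\to\Gamma$ over $q$ is $Z_0\times\{q\}$ as a set, and $\deg(\Phi_0)=\deg(\Phi)$;
\item[(ii)] $T\subset A_0$. Moreover, either $Z_0$ is a linear space and $\dim(A_0/T)=\varepsilon$, or else $\varepsilon=1$, $T=A_0$ and $Z_0$ is a non-linear hypersurface in $\langle Z_0\rangle=\p^{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) All the preimages of a singular point of $Z_q$ lying in $U$ belong to $\Lambda$. So $Z_0\cap U$ is the singular locus of $Z_q\cap U$, it has dimension $k$, and $\deg(\Phi_0)=\deg(\Phi)$. The irreducible set $Z_0\times\{q\}$ lies in $\{\det(\hess)=0\}$ and contains the general point $(z,q)$ of $I$, so it lies in $I$. Conversely, every component of a general fibre of $I\to\Gamma$ meets $\pi^{-1}(U)$.

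(ii) The quadrics of $\Gamma$ near $q$ have the same rank as $q$, whence $T\subset A_0$. Now $\dim(T)=\alpha-\varepsilon-k$ by (i), while $\dim(A_0)=\alpha-\dim\langle Z_0\rangle$. Thus $\dim(A_0/T)=k+\varepsilon-\dim\langle Z_0\rangle$.
\end{proof}

In particular $Z_0$ is a local complete intersection, so its normal sheaf $\N$ in $Z$ is locally free of rank $m$. By adjunction, $\det(\N)=\O_{Z_0}(e)$, where the integer $e$ is determined by
\begin{equation}\label{eq:e}
\omega_{Z_0}=\O_{Z_0}(e-i).
\end{equation}
As $Z_q$ is singular along $Z_0$, the section $q$ vanishes in $\N^*(1)$. It therefore defines a symmetric map
$$h:\N\to\N^*(1),$$
which is an isomorphism at $z$. Taking determinants, we get $m\geq 2e$.

For $y\in\Lambda-X$ and $w\in V$, the vector $y\cdot w$ is tangent to $\widehat Z$ at $\Phi(y)$, and it is tangent to $\widehat{Z}_0$ if $w\in\widehat\Lambda$. So we get on $\Lambda-X$ a map
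$$\Theta:(V/\widehat\Lambda)\otimes\O(-1)\to\Phi_0^*(\N(-1)).$$
Since $Z$ is smooth, $\Theta$ extends by continuity to any birational model of a subvariety of $\Lambda$ not contained in $X$ on which $\Phi_0$ and the map to $\Lambda$ are both morphisms.

If $\Phi_0$ has a fixed component then it is a linear isomorphism onto $Z_0=\p^k$, and $X\cap\Lambda$ is a hyperplane. Otherwise $X\cap\Lambda$ has codimension at least $2$ in $\Lambda$, and we have:

\begin{lemma}\label{lem:normal}
Assume that $\Phi_0$ has no fixed component. Then:
\begin{enumerate}
\item[(i)] $Z_0$ is smooth along $\Phi(\Lambda-X)$, and $\Theta$ is an isomorphism on $\Lambda-X$. In particular, $\Phi_0^*\N\cong\O(1)^m$ there;
\item[(ii)] $m=2e$, and $h$ is an isomorphism;
\item[(iii)] a general line of $\Lambda$ is mapped isomorphically onto a conic, so $k\geq 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in\Lambda-X$. The Hessian of $Z_q$ at $\Phi(y)$ pulls back to that of the quadric $q$, which has rank $m$. So its kernel has dimension at most $k$. This kernel contains the Zariski tangent space to $Z_0$, hence $Z_0$ is smooth at $\Phi(y)$. Furthermore $\Theta$ pulls $h$ back to a non-zero constant multiple of the non-degenerate form $q$ on $V/\widehat\Lambda$. This gives (i).

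A general line of $\Lambda$ avoids $X$. Comparing degrees on it we get $2e=m$, so $\det(h)$ is a non-zero constant. If this line were a double cover of a line then the summands of $\Phi_0^*\N$ on it would have even degree, contradicting (i).
\end{proof}

\begin{proposition}\label{prop:quadric}
Assume $\varepsilon=1$.
\begin{enumerate}
\item[(i)] If $Z_0$ is linear then $m\geq 2e+1$.
\item[(ii)] Otherwise $Z_0$ is a quadric of dimension $k=\nu$, with at most one singular point.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\varepsilon=1$, the map $\gamma$ is birational onto the hypersurface $Z^*$ by reflexivity, and $\xi^{\alpha-1}>0$. Write $I\sim d\xi-tL$, where $d>0$. As $\gamma$ contracts $I$, we have $d\,\xi^{\alpha-1}=t\,L\cdot\xi^{\alpha-2}$. Hence
\begin{equation}\label{eq:t}
t>0\qquad\text{and}\qquad L\cdot\xi^{\alpha-2}>0.
\end{equation}
Let $\con'\subset\con$ be the preimage of a general linear subspace of $\p(A)$ of codimension $\dim(\Gamma)$, which we may take through $q$. By Bertini's theorem $\con'$ is smooth, and $Z_0$ is a connected component of the reduced divisor $I\cap\con'$. Since $\xi$ is trivial on $Z_0$, we get from \eqref{eq:K}
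\begin{equation}\label{eq:adj}
N_{Z_0/\con'}=\O_{Z_0}(-t),\qquad\omega_{Z_0}=\O_{Z_0}(1-\nu-t).
\end{equation}
Let $D:=\deg(Z_0)$, so that also $\omega_{Z_0}=\O_{Z_0}(D-k-2)$. Then \eqref{eq:e} and \eqref{eq:adj} give $i-e=\nu+t-1=k+2-D$, and so
$$m-2e=t+1-D.$$
This proves (i). In case (ii), $\Phi_0$ has no fixed component. So $m=2e$, whence
$$D=t+1\qquad\text{and}\qquad k=\nu+2(t-1)\geq\nu.$$

We claim that $kt\leq 2\nu-1$. Call a prime divisor of $\con$ \emph{horizontal} if it dominates $Z$, and \emph{vertical} otherwise. The class of a vertical divisor is a positive multiple of $L$. Write the divisor of $\det(\hess)$ as $R_{\rm hor}+R_{\rm ver}$, with $R_{\rm hor}\sim r\xi-\tau L$ and $R_{\rm ver}\sim(\tau-\nu)L$. Every component of $R_{\rm hor}$ could have been chosen as $I$, so it satisfies \eqref{eq:t}. Moreover $I$ appears with multiplicity at least $k$, the corank of $\hess$ along $I$. Thus $\tau\geq kt$.

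By \eqref{eq:df} and continuity, the functional $df_{q'}\in A^*$ is proportional to $z'$ for every $(z',q')\in\con$. So we can write $df_{q'}=\theta(z',q')\,z'$, where $\theta$ is a section of $r\xi-L$. Again by \eqref{eq:df}, $\theta$ has the same divisor as $\det(\hess)$ over $U$. Its divisor is therefore $R_{\rm hor}+R'_{\rm ver}$, with $R'_{\rm ver}\sim(\tau-1)L$ vertical and effective.

Let us show that $R'_{\rm ver}\geq 2R_{\rm ver}$. Let $B$ be a component of $R_{\rm ver}$, of multiplicity $\rho\geq 1$. Let $P\subset\p(A)$ be a general plane. Then $\gamma^{-1}(P)$ is a smooth curve, mapped birationally onto $Z^*\cap P$. By \eqref{eq:t} it meets $B$, and it does so transversally at a general point $(z',q')$ of $B$. At this point $\Omega_{\gamma^{-1}(P)/P}$ has length $\rho$, so the corresponding branch of $Z^*\cap P$ has multiplicity $\rho+1$. As $f$ vanishes on this branch, the partial derivatives of $f_{|P}$ have multiplicity at least $\rho$ at $q'$. Hence they vanish on the branch to order at least $\rho(\rho+1)\geq 2\rho$. The image of $d\gamma$ at $(z',q')$ lies in the hyperplane of $\p(A)$ defined by $z'$. By transversality there is thus some $q''\in P$ not vanishing at $z'$. The derivative of $f$ in the direction $q''$ equals $\theta$ times a unit near $(z',q')$, so $\theta$ vanishes along $B$ to order at least $2\rho$.

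It follows that $\tau-1\geq 2(\tau-\nu)$, which proves the claim. Since $k\geq\nu$, we get $t=1$. Hence $D=2$ and $k=\nu$.

Finally, let $\Sigma$ be the vertex of the quadric $Z_0$. We compute $\mathcal Ext^1(\Omega_{Z_0},\O_{Z_0})$ from the two embeddings of $Z_0$ as a divisor, in $\p^{k+1}$ and in $\con'$. This yields $\O_{\Sigma}(2)\cong\O_{\Sigma}(-1)$, so $\Sigma$ is empty or a point.
\end{proof}

Summing up, one of the following holds:
\begin{enumerate}
\item[(L)] $\Phi_0$ is a linear isomorphism onto $Z_0=\p^k$, and $m\geq 2e+\varepsilon$;
\item[(P)] $\Phi_0$ has no fixed component, $Z_0=\p^k$ and $\varepsilon=0$;
\item[(Q)] $\Phi_0$ has no fixed component, $Z_0$ is a quadric of dimension $k=\nu\geq 2$ with at most one singular point, and $T=A_0$.
\end{enumerate}

\subsection{The restriction of $\Phi$ to a vertex}

In this subsection we are in case (P) or (Q). Let $\Pi\subset\Lambda$ be a general plane. The map $\Phi_{|\Pi}$ is generically finite and its base scheme $X\cap\Pi$ is finite. At each base point some conic of the system is smooth, for otherwise the image would be a curve. So $X\cap\Pi$ is curvilinear. Set
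$$s:=\length(X\cap\Pi).$$
The map is resolved by a composition $\sigma:\widetilde\Pi\to\Pi$ of $s$ blowings-up of points. Let $\psi:\widetilde\Pi\to Z_0$ be the resulting morphism, let $H:=\sigma^*\O(1)$, and let $E$ be the sum of the total transforms of the exceptional curves. Then $L=2H-E$ on $\widetilde\Pi$, and $L^2=4-s>0$.

\begin{lemma}\label{lem:s}
If $s\geq 2$ then $A_{|\Lambda}\subset\langle g\rangle+x_0\widehat\Lambda^*$ for some quadric $g$ and some linear form $x_0$ on $\Lambda$. If moreover $k\geq 3$ then $s=2$.
\end{lemma}

\begin{proof}
A subscheme of length $2$ of $X\cap\Pi$ spans a line contracted by $\Phi$. We claim that some hyperplane $\{x_0=0\}\subset\Lambda$ is contracted to a point, which is the first assertion. This is clear if $k=2$. If $k\geq 3$, consider the proper closed subset of $\Lambda$ where $\Phi_0$ is undefined or ramified. It contains the contracted line. By Bertini's theorem, this line is the whole intersection of $\Pi$ with a divisorial component of that subset. So this component is a hyperplane, and its general line is contracted. This proves the claim.

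As $\dim(A_{|\Lambda})\geq k+1$, the space $A_{|\Lambda}$ contains $x_0$ times a $k$-dimensional space of linear forms. If $k\geq 3$, these forms have no common zero on $\Pi$. So $X\cap\Pi$ is contained in a line and in a conic not containing it, and $s=2$.
\end{proof}

\begin{lemma}\label{lem:chi}
Assume $\ch_2(\N)=\kappa L^2$ in $H^4(Z_0,\q)$. Then $\kappa\leq-m/4$ in case {\rm (P)}, and $\kappa\leq 0$ in case {\rm (Q)}.
\end{lemma}

\begin{proof}
Let $C\subset Z_0$ be the image of a general line of $\Lambda$. In case (P), let $S$ be the plane $\langle C\rangle$. In case (Q) this plane is not contained in $Z_0$, because $C$ passes through two general points. We then let $S$ be the section of $Z_0$ by a general $\p^3\subset\langle Z_0\rangle$ containing $C$. In both cases $S$ is an integral surface, and $C\subset S$ is a Cartier divisor of class $2L$ or $L$.

By Lemma \ref{lem:normal}, $\N(-j)_{|C}\cong\O_{\p^1}(1-2j)^m$ has no sections for $j\geq 1$. Hence $H^0(S,\N(-j))=0$ for all $j\geq 1$. Since $\N\cong\N^*(1)$, Serre duality gives $H^2(S,\N(-1))\cong H^0(S,\N\otimes\omega_S)^*=0$. Therefore $\chi(S,\N(-1))\leq 0$. On the other hand,
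$$\ch(\N(-1))=m-\tfrac m2L+\kappa L^2+\cdots$$
By Riemann--Roch, $\chi(S,\N(-1))$ equals $\kappa+m/4$ if $S$ is a plane, and $2\kappa$ if $S$ is a quadric.
\end{proof}

\begin{proposition}\label{prop:P}
In case {\rm (P)} we have $k=2$, $\nu=4$ and $\ch_2(\N)=-\frac m4L^2$. Moreover $\dim H^4(Z,\q)\geq 2$.
\end{proposition}

\begin{proof}
Write $\ch_2(\N)=\kappa L^2$. The transpose of $\Theta$ gives on $\widetilde\Pi$ an exact sequence
$$0\to\psi^*(\N^*(1))\to\O(H)^m\to\mathcal K\to 0.$$
We make two remarks on $\mathcal K$. First, the composition
$$\O(H-E)^m\xrightarrow{\ \Theta\ }\psi^*\N\xrightarrow{\ h\ }\psi^*(\N^*(1))\to\O(H)^m$$
is a constant invertible matrix times the equation of $E$. So $\mathcal K$ is annihilated by the ideal of $X\cap\Pi$. Secondly, $A_0$ generates $\N^*(1)$ because $Z_0$ is linear. The resulting map $A_0\otimes\O\to\O(H)^m$ is $q'\mapsto q'(y,-)$, which is defined on $\Pi$. So $\mathcal K$ is the pull-back of a sheaf on $\Pi$.

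Hence $\mathcal K$ is the pull-back of a module over the curvilinear scheme $X\cap\Pi$. Such a module is a direct sum of structure sheaves of subschemes $\eta\subset X\cap\Pi$. We have $\sigma^*\O_\eta=\O_{E_\eta}$ for an effective divisor $E_\eta$ with $-E_\eta^2=L\cdot E_\eta=\length(\eta)$. It follows that $\ch_2(\mathcal K)=\frac12L\cdot c_1(\mathcal K)$. Since $c_1(\mathcal K)=\frac m2E$, we get $\ch_2(\mathcal K)=ms/4$. As $\N^*(1)\cong\N$, the exact sequence yields
$$(4-s)\kappa=\frac m4(2-s).$$
By Lemma \ref{lem:chi} this forces $s=3$ and $\kappa=-m/4$. Then $k=2$ by Lemma \ref{lem:s}, and $\nu=2(3+e)-(2+m)=4$. Thus $\Phi_0$ is a quadratic Cremona transformation of the plane, and $\Phi$ is birational by Lemma \ref{lem:contact}(i).

Suppose now that $H^4(Z,\q)=\q L^2$. On a resolution of $\Phi$, let $d_j:=H^{r-j}\cdot L^j$, where $H$ is the hyperplane class of $\p^r$. Thus $d_0=1$, $d_1=2$ and $d_r=\deg(Z)$. Recall that $I=\con$, so $Z_0$ is a general fibre of $\gamma$. Given a subvariety $Y\subset Z$ of codimension at least $2$, apply generic smoothness to $\pi^{-1}(Y)\to\Gamma$. We see that, for general $q$, the plane $Z_0$ meets $Y$ transversally in finitely many points, all lying in any prescribed dense open subset of $Y$.

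We apply this first to the base locus of $\Phi^{-1}$. It shows that $\Phi^{-1}$ has the same degree as $\Phi_0^{-1}$, namely $2$. So $d_{r-1}=2d_r$. We apply it next to the closure $Y$ of $\Phi(M)$, where $M\subset\p^r$ is a general linear subspace of codimension $2$. The points of $Y\cap Z_0$ correspond to isolated points of the linear space $M\cap\Lambda$, so $Y\cdot Z_0\leq 1$. By assumption the class of $Y$ is $(d_{r-2}/d_r)L^2$. Hence $d_{r-2}\leq d_r$, and $d_{r-1}\geq 2d_{r-2}$.

The ratios $d_{j+1}/d_j$ are non-increasing by the Khovanskii--Teissier inequalities. So $d_{r-1}=2^{r-1}$. This means that $r-1$ general quadrics of $A$ contain a curve of degree $2^{r-1}$ with no component in $X$. By B\'ezout's inequality this curve is their whole intersection, so $X$ is finite. As $X\cap\Lambda\neq\emptyset$, some fixed $x\in X$ lies in the vertex of every quadric of $\Gamma=Z^*$. But $Z^*$ spans $\p(A)$, because $Z$ is not a cone. Then all the quadrics of $A$ are singular at $x$, and $\Phi$ is not generically finite. This is a contradiction.
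\end{proof}

\begin{proposition}\label{prop:Q}
In case {\rm (Q)} one of the following holds:
\begin{enumerate}
\item[(Q1)] $A_{|\Lambda}=\langle g\rangle\oplus x_0\widehat\Lambda^*$, that is, $\Phi_0$ is the inverse of a stereographic projection;
\item[(Q2)] $\nu=4$, $Z_0$ is a smooth $4$-dimensional quadric, and $\ch_2(\N)$ is not a multiple of $L^2$. In particular $\dim H^4(Z,\q)\geq 2$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $s\geq 2$ then (Q1) holds by Lemma \ref{lem:s}, as $\dim(A_{|\Lambda})=k+2$.

Suppose first that $Z_0$ is a singular quadric threefold. Its equation gives a relation $q_1q_2=q_3q_4$ among linearly independent quadrics on $\Lambda=\p^3$. By unique factorization, $(q_1,q_2,q_3,q_4)=(l_1l_3,l_2l_4,l_1l_4,l_2l_3)$ for linear forms $l_j$. By linear independence, $\{l_1=l_2=0\}$ and $\{l_3=l_4=0\}$ are two distinct lines. A point of these lines outside $X$ would be mapped to the vertex of $Z_0$, contradicting Lemma \ref{lem:normal}(i). So both lines lie in $X$, and $s\geq 2$.

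From now on $Z_0$ is not a singular threefold. If $s=1$ then $k\geq 3$, since $4-s=2\deg(\Phi_0)$ when $k=2$. Moreover $X\cap\Lambda$ contains a linear space of codimension $2$ in $\Lambda$. A general hyperplane through it is mapped onto a $\p^{k-1}\subset Z_0$. This is impossible for our quadric, which has at most one singular point.

If $s=0$ then $\psi^*\N\cong\O_\Pi(1)^m$, so $\ch_2(\N)$ has positive degree on $\Pi$. By Lemma \ref{lem:chi} it is not a multiple of $L^2$. Among the quadrics with at most one singular point, $H^4$ has rank greater than one only for the singular threefold and the smooth fourfold. So $Z_0$ is a smooth fourfold. Then $\ch_2(T_{Z_0})=L^2$, and hence $\ch_2(T_Z)$ is not a multiple of $L^2$ either. This gives (Q2).
\end{proof}

\subsection{Moving the base points}

We now let $q$ vary in $\Gamma$ and estimate the dimension of the locus swept out by $X\cap\Lambda$. For $y\in\widehat\Lambda$, let $\mu(y)$ be the rank of the map
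$$A_0\to(V/\widehat\Lambda)^*,\qquad q'\mapsto q'(y,-).$$
Equivalently, $m-\mu(y)$ is the dimension of the space of those $w\in V/\widehat\Lambda$ for which $y\cdot w$ lies in the linear span of $\widehat{Z}_0$.

\begin{lemma}\label{lem:move}
Let $x$ be a general point of an irreducible component $X_0$ of $X\cap\Lambda$. Then
$$\dim(X)\geq\dim(X_0)+\mu(x)-\dim(A_0/T).$$
\end{lemma}

\begin{proof}
Consider the set of pairs $(q_1,x_1)\in\widehat\Gamma\times\widehat X$ such that $q_1(x_1,-)=0$. As $q$ is general, $\{q\}\times\widehat X_0$ is a component of the fibre over $q$ of an irreducible component $\mathcal X$ of this set dominating $\widehat\Gamma$. By generic smoothness, both $\mathcal X$ and $\mathcal X\to\widehat\Gamma$ are smooth at $(q,x)$. So each $q'\in T$ lifts to a tangent vector $(q',x')$ of $\mathcal X$, and this satisfies
$$q'(x,-)+q(x',-)=0.$$
Since $q$ is non-degenerate on $V/\widehat\Lambda$, the vectors $x'$ span a subspace of $V/\widehat\Lambda$ of dimension at least $\mu(x)-\dim(A_0/T)$. The image of the differential of $\mathcal X\to V$ also contains the tangent space to $\widehat X_0$, which lies in $\widehat\Lambda$. The rank of this differential is at most $\dim(\widehat X)$, and the inequality follows.
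\end{proof}

\begin{lemma}\label{lem:mu}
Let $x\in X\cap\Lambda$ and let $p\in\Lambda$ be general. If the embedded tangent space to $Z_0$ at the point $p\cdot x$ is the whole of $\langle Z_0\rangle$ then $\mu(x)\geq m-e$.
\end{lemma}

\begin{proof}
The map $\Phi$ induces an isomorphism from $\langle p,x\rangle$ onto a line $\ell\subset Z_0$, sending $x$ to $p\cdot x$. So $\Theta$ extends to a map $\O_\ell(-1)^m\to\N(-1)_{|\ell}$. It is an isomorphism at $p$ and its determinant has degree $e$. Hence its kernel at $x$ has dimension at most $e$. This kernel consists of the $w\in V/\widehat\Lambda$ such that $x\cdot w$ is tangent to $\widehat Z_0$ at $p\cdot x$. By hypothesis it has dimension $m-\mu(x)$.
\end{proof}

\begin{proposition}\label{prop:b=1}
In cases {\rm (L)} and {\rm (Q1)}, $\Phi$ is a special birational transformation of type $(2,1)$.
\end{proposition}

\begin{proof}
In both cases $X\neq\emptyset$ and $\Phi_0$ is birational, so $\Phi$ is birational. By Proposition \ref{prop:criterion} it suffices to show that $\dim(X)\geq i-2$.

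In case (L) we have $i=k+1+e$, and $X\cap\Lambda$ has dimension $k-1$. Lemma \ref{lem:mu} gives $\mu(x)\geq m-e\geq e+\varepsilon$ for all $x\in X\cap\Lambda$. Since $\dim(A_0/T)=\varepsilon$, Lemma \ref{lem:move} gives $\dim(X)\geq k-1+e=i-2$.

In case (Q1) we have $i=k+e$, $m=2e$ and $T=A_0$. The set $X\cap\Lambda=\{x_0=g=0\}$ has pure dimension $k-2$. By Lemma \ref{lem:move} and the semicontinuity of $\mu$, it is enough to find one point $x\in X\cap\Lambda$ with $\mu(x)\geq e$.

If $g$ has rank one on $\{x_0=0\}$, we may take $g=x_1^2$. The equation of $Z_0$ is then $(x_0^2)(x_1^2)=(x_0x_1)^2$. For $x\in X\cap\Lambda$ these three coordinates vanish at $p\cdot x$, which is therefore a singular point of $Z_0$. So Lemma \ref{lem:mu} applies.

Otherwise a general vector $y$ with $x_0(y)=0$ is a sum $x+x'$ with $x,x'\in X\cap\Lambda$. By Lemma \ref{lem:normal}(i), $\Theta$ is injective at $y$, and the tangent space to $Z_0$ at $\Phi(y)$ is a hyperplane of $\langle Z_0\rangle$. Hence $\mu(y)\geq m-1$. The map defining $\mu(y)$ is linear in $y$, so $\mu(x)+\mu(x')\geq 2e-1$. One of the two summands is thus at least $e$.
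\end{proof}

\subsection{Proof of the main results}

Only the cases (P) and (Q2) are left. We recognize $Z$ from its variety of lines.

\begin{proposition}\label{prop:grass}
In cases {\rm (P)} and {\rm (Q2)}, $Z$ is a Grassmannian of lines.
\end{proposition}

\begin{proof}
In both cases $\nu=4$ and $\dim H^4(Z,\q)\geq 2$. If $\delta(Z)\geq 5$ then $Z$ embeds in $\p^{2r-4}$, contradicting Barth's theorem \cite{barth}. So $\delta(Z)\leq 4$. On the other hand, a conic-connected prime Fano manifold satisfies $\nu\leq\delta(Z)$, with equality if and only if it is an LQEL-manifold \cite[Proposition 3.2]{i-r2}. Hence $Z$ is an LQEL-manifold with $\delta(Z)=4$.

By \cite[Theorem 2.3(4) and Proposition 1.3]{russo}, $\mathcal L_z\subset\p^{r-1}$ is then a non-degenerate and linearly normal QEL-manifold, of dimension $n:=r/2$ and secant defect $2$. The manifolds in Theorem \ref{thm:i-r}, (i) and (iii), have secant defect $1$. So $\mathcal L_z$ is either a prime Fano manifold or a Segre variety.

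Suppose that it is a prime Fano manifold. Its index is then $(n+2)/2$, by \cite[Theorem 2.1(5)]{russo}. A plane $P\subset Z$ through $z$ gives a line $l_P\subset\mathcal L_z$, and \cite[Proposition 1.3]{a-c} yields
$$-K_{\mathcal L_z}\cdot l_P=\ch_2(T_Z)\cdot P+\frac n2.$$
So $\ch_2(T_Z)\cdot P=1$ for every such $P$. In case (Q2) we have $\ch_2(T_{Z_0})=L^2$. Then $\ch_2(\N)$ vanishes on both families of planes of $Z_0$, so it is zero, contrary to (Q2). In case (P) we take $P=Z_0$ and get $3/2-m/4=1$. Then $r=i=4$, and $Z$ is a quadric hypersurface by the Kobayashi--Ochiai theorem. This contradicts $\alpha-r\geq 2$.

Therefore $\mathcal L_z=\p^a\times\p^{a'}$. As it spans $\p^{r-1}$, we have $(a+1)(a'+1)=2(a+a')$, so $\mathcal L_z$ is the Segre variety $\p^1\times\p^{n-1}$. A Fano manifold of Picard number one having the same variety of minimal rational tangents at a general point as an irreducible Hermitian symmetric space is isomorphic to it \cite{mok}. Thus $Z=\g(1,n+1)$.
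\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
By Lemma \ref{lem:first}(ii), $Z$ has codimension at least $2$. So one of the cases (L), (P), (Q1) and (Q2) holds, and we conclude by Propositions \ref{prop:b=1} and \ref{prop:grass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The varieties in (i)--(iii) are clearly parametrized by quadrics, and so are conics and quadric surfaces, which appear in (ii) and (iii). The others are parametrized by quadrics by Theorem \ref{thm:f-h}. This property is preserved by projections. The converse follows from Proposition \ref{prop:nonprime} and Theorems \ref{thm:f-h} and \ref{thm:prime}.
\end{proof}

We now go back to special birational transformations. Passing to the linearly normal model of $Z$ replaces $A$ by $H^0(\mathcal I_X(2))$, so it does not change the base scheme.

\begin{corollary}\label{cor:special}
Let $\Phi:\p^r\da Z$ be a special birational transformation of type $(2,b)$ onto a linearly normal prime Fano manifold, and let $n:=\dim(X)$. Then one of the following holds:
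\begin{enumerate}
\item[(i)] $Z$ is a projective space or a quadric hypersurface;
\item[(ii)] $b=1$ and $Z$ is as in Theorem \ref{thm:f-h};
\item[(iii)] $b=2$, $X\subset\p^{2n+2}$ is a rational normal scroll and $Z=\g(1,n+2)$.
\end{enumerate}
In particular, if $Z\neq\p^r$ then $Z$ is an LQEL-manifold and $\delta(Z)=2b+(2b-1)\delta(X)$. So \cite[Question 1]{a-s} has a negative answer. Moreover, if $b=2$ then $X$ is a Severi variety, a hyperplane section of a Severi variety, or a rational normal scroll.
\end{corollary}

\begin{proof}
The list follows from Theorem \ref{thm:prime} and from \cite[Theorem 1]{a-s}, which says that a special transformation of type $(2,b)$ onto a Grassmannian of lines is as in (ii) or (iii). By \cite[Lemma 1]{a-s}, the formula for $\delta(Z)$ is equivalent to the LQEL property. The latter holds for quadrics and Grassmannians of lines, and the case $b=1$ is settled in \cite{a-s}, after Question 1. The last assertion now follows from \cite[Theorem 2.6]{e-sb} if $Z=\p^r$, and from \cite[Theorem 5]{a-s} otherwise.
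\end{proof}

\begin{corollary}\label{cor:tangential}
Let $M\subset\p^N$ be a secant defective manifold. If the image of its projection from a general tangent space is smooth of positive dimension, then this image is one of the varieties of Theorem \ref{thm:main}.
\end{corollary}

\begin{proof}
The image is dominated by the projectivized tangent space through the second fundamental form, which is a system of quadrics. This goes back to Scorza; see \cite[Theorem 2.3(1)]{russo} and the comment preceding it.
\end{proof}

\begin{remark}\label{rem:open}
The three exceptions in Theorem \ref{thm:prime} are necessary, as the special transformations of type $(2,2)$ already show. For these targets Theorem \ref{thm:main} identifies $Z$ but does not describe $\Phi$. No short list of maps can be expected for $Z=\p^r$, since quadro-quadric Cremona transformations correspond to Jordan algebras of rank three \cite{p-r}. Our method needs a degenerate tangent hyperplane, so it says nothing about $\Phi$ when $Z$ is a projective space or a quadric. By Corollary \ref{cor:special}, the following is all that remains of the classification of special birational transformations defined by quadrics.
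\end{remark}

\begin{question}
Which are the special birational transformations of type $(2,b)$, with $b\geq 3$, onto a projective space or onto a quadric hypersurface?
\end{question}

\end{document}
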